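\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\Lb}{\underline{L}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[]{The Threshold of Blowup for Supercritical Wave Maps into Prolate Ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve the threshold problem for an energy supercritical geometric wave equation, namely for corotational wave maps from $\R^{1+3}$ into a sufficiently elongated three-dimensional ellipsoid. No restriction is placed on the size of the data. Every solution either disperses or blows up by concentrating a harmonic map. Generic blowup is stable and occurs at the scale $(T-t)^{1/\gamma}$, where $\gamma$ is an explicit function of the axis ratio. In particular, it is not self-similar. An open and dense part of the boundary of the set of dispersing data is a hypersurface. It separates dispersion from generic blowup, and the solutions on it blow up at the scale $(T-t)^{2/\gamma}$. Near-critical solutions obey a scaling law with the universal exponent $1/\gamma$. The proof rests on a new a priori estimate for the time derivative which breaks the supercritical scaling.
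\end{abstract}
\maketitle

\section{Introduction}
We consider wave maps from Minkowski space $\R^{1+3}$ into the ellipsoid
\[
\mc N_b=\{(X,X_4)\in\R^3\times\R:\ b^{-2}|X|^2+b^{-4}X_4^2=1\},\qquad b\geq1,
\]
whose axis ratio is $b$. Its overall size plays no role. Let $\psi$ be the distance from the north pole, so that the metric is $d\psi^2+g(\psi)^2d\Omega^2$, and let $\psi=\psi_e$ be the equator. A corotational wave map is described by a function $\psi(t,r)$ with $\psi(t,0)=0$ and
\begin{equation}\label{wm}
\Big(\partial_t^2-\partial_r^2-\frac2r\partial_r\Big)\psi+\frac{F(\psi)}{r^2}=0,\qquad F:=(g^2)'.
\end{equation}
Under the symmetry $\psi\mapsto\psi(\cdot/\lambda,\cdot/\lambda)$, the conserved energy
\[
E=\int_0^\infty\big(r^2\psi_t^2+r^2\psi_r^2+2g(\psi)^2\big)dr
\]
is multiplied by $\lambda$. Hence Equation \eqref{wm} is energy supercritical.

For such equations, small data disperse and large data may blow up. The \emph{threshold problem} asks what separates the two regimes. Numerical experiments, beginning with Choptuik's work on gravitational collapse \cite{C93}, suggest a common answer. The threshold should be a hypersurface, the solutions on it should blow up in a universal but non-generic way, and nearby solutions should obey a power law with a universal exponent. For wave maps into spheres, see \cite{BCT00,LHI00,BBM17}. Chen, Donninger, Glogi\'c, McNulty, and Sch\"orkhuber \cite{CDGMS} constructed a candidate for such a hypersurface for the quadratic wave equation, which serves as a toy model for the geometric equations. They pointed out that the threshold problem itself was entirely open in the supercritical regime. Stability of a blowup solution up to co-dimension one does not settle it. One must also follow the large solutions on both sides of the hypersurface to their final states.

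We establish the whole picture for Equation \eqref{wm} when $b$ is large, and we do so globally in the space of corotational data.

\subsection{Statement of the Main Result}
For $b>\sqrt8$, define $\gamma\in(0,\frac12)$ by
\[
\gamma(1-\gamma)=\epsilon:=2/b^2.
\]
Equation \eqref{wm} has an increasing static solution $Q$ with $Q(0)=0$, $Q'(0)=1$, and $\psi_e-Q(r)\simeq r^{-\gamma}$ for large $r$. We take data
\[
(\psi,\psi_t)|_{t=0}=(rf_0,rf_1),\qquad \mb f=(f_0,f_1)\in\mc X,
\]
where $\mc X$ is the Hilbert space of real radial pairs with $\langle x\rangle^5\mb f\in H^{12}(\R^5)\times H^{11}(\R^5)$. We write $T=T(\mb f)$ for the lifespan of the solution and set
\[
\lambda(t):=|\psi_r(t,0)|^{-1},\qquad \mc G:=\{\mb f\in\mc X:T(\mb f)=\infty\}.
\]

\begin{theorem}\label{main}
There is a number $b_0$ such that the following holds for all $b\geq b_0$.
\begin{enumerate}[(i)]
\item \emph{(Classification.)} If $\mb f\in\mc G$, then $\|\psi(t,\cdot)\|_{L^\infty}\to0$ as $t\to\infty$. If $\mb f\in\mc X\setminus\mc G$, then there are $c_1\geq0$, $c_2\in\R$, and a sign such that, as $t\to T$,
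\[
\lambda(t)^\gamma=c_1(T-t)+c_2(T-t)^2+O\big((T-t)^3\big),\qquad
\big|\psi(t,r)\mp Q\big(\tfrac r{\lambda(t)}\big)\big|\lesssim r^{3/2}.
\]
\item \emph{(Generic behavior.)} Let $\mc B$ be the set of blowup data with $c_1>0$. The sets $\mc G$ and $\mc B$ are open and nonempty, and $\mc G\cup\mc B$ is dense in $\mc X$.
\item \emph{(Threshold.)} The boundary $\partial\mc G$ is nonempty, and all data in it blow up with $c_1=0$. It has a relatively open and dense subset $\Sigma$ which is a $C^{1,1}$ hypersurface and on which $c_2>0$. Locally, one side of $\Sigma$ lies in $\mc G$ and the other lies in $\mc B$.
\item \emph{(Scaling law.)} Let $\mu\mapsto\mb f_\mu$ be a $C^1$ curve that crosses $\Sigma$ transversally at $\mu=0$ and enters $\mc G$. Then there is a $C>0$ such that the corresponding solutions satisfy
\[
\max_{0\leq t\leq T(\mb f_0)+1}|\partial_r\psi_\mu(t,0)|=\big(C+o(1)\big)\mu^{-1/\gamma}\qquad\text{as }\mu\to0^+.
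\]
\end{enumerate}
\end{theorem}

\begin{remark}
\textit{The mechanism.} Between the core $r\lesssim\lambda$ and the scale of the data, the solution is close to the equator, with $\psi_e-\psi\approx\text{const}\cdot a(t)r^{-\gamma}$ and $a\approx\lambda^\gamma$. We show that $a$ is a uniformly $C^3$ function of time and of the data, however small the core becomes. Blowup means that $a$ reaches zero. Generically it does so with nonzero slope, and at the threshold it touches zero tangentially.
\end{remark}

\begin{remark}
\textit{The a priori estimate.} The main step is the bound $|\psi_t|\lesssim r^{-1+\delta/2}$, for some $\delta>0$ and all solutions. Scaling would only suggest $r^{-1}$. The function $\psi_t$ solves a wave equation with the time-dependent potential $F'(\psi)/r^2$. We observe that the $r^p$ identity of Dafermos and Rodnianski \cite{DR10}, with $p=1$, has a nonnegative bulk term for \emph{every} potential between $0$ and $2/r^2$. Since $F'$ takes values in $[-\epsilon,2]$, this narrowly fails to apply. We close the gap by letting the multiplier depend on the solution.
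\end{remark}

\begin{remark}
\textit{What is not proved.} Our critical solutions are not self-similar. We do not prove that the self-similar solutions of \cite{BCT00} for the round sphere, or of \cite{CDGMS} for the quadratic equation, lie on a threshold. We do not treat maps without symmetry, and we have not computed $b_0$.
\end{remark}

\subsection{Further results and discussion of related problems}
For $b=1$, Shatah \cite{S88} found self-similar blowup. Its stability was proved in \cite{D11,CDX16} in the corotational class and recently, without symmetry, by Donninger and Moscatelli \cite{DM26}. The excited profiles were constructed by Bizo\'n \cite{B00}. The first of them is the conjectured critical solution. The corresponding threshold conjectures for the cubic wave equation \cite{GMS20} and for Yang--Mills fields \cite{BGW26} likewise rest on numerics and mode analysis. In the energy critical case, threshold dynamics near the ground state is understood, see for instance \cite{KNS13}, but there the energy controls the scaling.

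The condition $b>\sqrt8$ comes from the stability of the equator map, which was studied by Baldes \cite{Ba84} and H\'elein \cite{H88}. Germain \cite{G09} related the minimizing properties of this map to the existence of smooth self-similar wave maps. Supercritical blowup by concentration of a static solution, at rates of the form $(T-t)^{k/\gamma}$, was constructed by Collot \cite{C18} for power nonlinearities and by Ghoul, Ibrahim, and Nguyen \cite{GIN18} for wave maps into $\mathbb S^d$ with $d\geq7$. These are the closest antecedents of the rates in Theorem \ref{main}. They concern specially prepared families of positive co-dimension, and we do not use their methods. To our knowledge, Theorem \ref{main} is the first determination of the threshold, and the first classification of all singularities in a symmetry class, for a supercritical wave maps equation that does form singularities.

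\subsection{Notation and Conventions}
We set
\[
u=t-r,\quad v=t+r,\quad L=\partial_t+\partial_r,\quad \Lb=\partial_t-\partial_r,\quad \varrho=\min\{r,1\},
\]
and $u_+=\max\{u,0\}$. Lines of constant $u$ and of constant $v$ are called outgoing and ingoing rays, respectively. They are parametrized by $r$. The symbol $D$ denotes the derivative with respect to $\mb f$. Implicit constants may depend on $b$ and on a bound for $\|\mb f\|_{\mc X}$, but never on the distance to the blowup time. Throughout, $b$ is so large that $\gamma<\frac1{200}$ and $\epsilon\leq\epsilon_0$, with $\epsilon_0$ from Lemma \ref{form}.

\subsection{Short overview of the paper}
Section \ref{sec:static} treats the static problem, and Section \ref{sec:linear} contains two linear estimates. In Section \ref{sec:apriori}, the first of these shows that every solution is almost static at small scales. The second then controls higher derivatives. We construct the function $a$ in Section \ref{sec:a} and show in Section \ref{sec:variation} that it can be moved freely by varying the data. The theorem is deduced in Section \ref{sec:proof}.

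\section{The Equation and Its Static Solutions}\label{sec:static}
Parametrize $\mc N_b$ by $|X|=b\sin\vartheta$, $X_4=b^2\cos\vartheta$. Put $\Gamma=\cos^2\vartheta+b^2\sin^2\vartheta\geq1$ and $\zeta=\Gamma^{-1}\cos^2\vartheta\in[0,1]$. Then $d\psi=b\,\Gamma^{1/2}d\vartheta$ and $g=b\sin\vartheta$, so
\[
F=\frac{2b\sin\vartheta\cos\vartheta}{\Gamma^{1/2}},\qquad F'=2\zeta^2-\epsilon(1-\zeta)^2,\qquad \frac{d\zeta}{d\psi}=-\frac F{\Gamma^2}.
\]
Thus $F$ is analytic, odd, $2\psi_e$-periodic, and positive on $(0,\psi_e)$. Moreover,
\begin{equation}\label{F}
|F|\leq2,\qquad -\epsilon=F'(\psi_e)\leq F'\leq F'(0)=2,\qquad |F''|\leq8,\qquad FF''\leq0.
\end{equation}
It is important that the upper bounds do not depend on $b$.

The function $\psi/r$ solves a radial semilinear wave equation on $\R^{1+5}$ with a smooth nonlinearity, and we use the standard local theory, cf.\ \cite{STZ94}. The sets $\{T(\mb f)>t\}$ are open, the solution depends smoothly on the data, and it can be continued as long as $\sup_r|\psi|/r$ stays bounded. Conservation of energy gives
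\begin{equation}\label{en}
|\psi(t,r)-\psi_\infty|\leq(E/r)^{1/2},
\end{equation}
where $\psi_\infty$ is the value at spatial infinity. It equals zero for data in $\mc X$.

\begin{lemma}\label{static}
The static solution $Q$ exists. Define an odd, $2\psi_e$-periodic function $\Pi$, and a function $\Theta$ on $(0,2\psi_e)$ which is odd about $\psi_e$, by
\[
\Pi(Q(r))=rQ'(r),\qquad\Theta(Q(r))=r^{-\gamma}.
\]
Then $\Pi$ and $\Theta$ are $C^5$, $\Theta'<0$, and
\begin{equation}\label{Pi}
\Pi(1+\Pi')=F,\quad 1+\Pi'\geq0,\quad F''\Pi\leq0,\quad|\Pi(\psi)|\leq|\psi|,\quad\Pi\Theta'=-\gamma\Theta.
\end{equation}
\end{lemma}
\begin{proof}
In the variable $x=\log r$, the static equation is $\ddot Q+\dot Q=F(Q)$. The origin is a saddle with exponents $1$ and $-2$. The point $(\psi_e,0)$ is a node with exponents $-\gamma$ and $\gamma-1$. Since $0<F(Q)\leq\epsilon(\psi_e-Q)$ on $(0,\psi_e)$ and $\epsilon<\frac14$, the triangle $\{Q>0,\ 0<\dot Q<\frac12(\psi_e-Q)\}$ is forward invariant. The unstable manifold of the origin enters it. Hence this orbit increases to the node and does not lie on its strong stable manifold, whose slope is $\gamma-1$.

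By the Poincar\'e--Dulac theorem, there are analytic coordinates near the node in which $\dot\xi_1=-\gamma\xi_1$ and $\dot\xi_2=(\gamma-1)\xi_2+c\,\xi_1^n$. Here $n=(1-\gamma)/\gamma>6$, and $c=0$ unless $n$ is an integer. Our orbit is a graph $\xi_2=|\xi_1|^n(c'+c''\log|\xi_1|)$. Together with its reflection through the node, it forms a $C^6$ curve on which $\Theta$ is a nonzero multiple of $\xi_1$. This proves the regularity at $\psi_e$. Near $0$, the graph of $\Pi$ is the unstable manifold.

The two identities in \eqref{Pi} follow from the definitions. As $\Pi$ and $F$ have the same sign, we get $1+\Pi'\geq0$ and $F''\Pi\leq0$. Finally, $F(Q)\leq2Q$ shows that $e^{2x}(\dot Q-Q)$ is nonincreasing, and so $\dot Q\leq Q$.
\end{proof}

\section{Linear Analysis}\label{sec:linear}
Consider classical solutions of
\begin{equation}\label{lin}
\Big(\partial_t^2-\partial_r^2-\frac2r\partial_r\Big)y+\frac{W(t,r)}{r^2}y=\frac{S}{r^2}.
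\end{equation}
Set $z=ry$ and $Z=Lz$, and assume that $y,Z=O(r)$ at the axis. Then $r\Lb Z=S-Wy$ and $rLy=Z-y$. For positive weights $m(r)$ and $\kappa(t,r)$, and with $\tilde p=rm'/m$, these two relations give
\begin{equation}\label{id}
\begin{gathered}
\Lb(mZ^2)+L(m\kappa y^2)+\frac mr\mc Q=\frac{2m}rSZ,\\
\mc Q:=\tilde pZ^2+2(W-\kappa)yZ+\big((2-\tilde p)\kappa-rL\kappa\big)y^2.
\end{gathered}
\end{equation}
We will integrate this over regions $\{t_0\leq t\leq t_1,\ u\leq u_0,\ v\leq V\}$. The axis contributes nothing. The terms on the future boundary are all nonnegative: they are $\int m(Z^2+\kappa y^2)dr$ on $t=t_1$, $2\int mZ^2dr$ on $u=u_0$, and $2\int m\kappa y^2dr$ on $v=V$.

Our first choice of $\kappa$ works for oscillating potentials, provided that $\tilde p$ is close to one.

\begin{lemma}\label{form}
There are absolute constants $\epsilon_0,\delta\in(0,\frac14)$ and a smooth function $\kappa_0:\R\to[\frac12,\frac32]$ with the following property. If $\kappa=\kappa_0(W)$, then $\mc Q\gtrsim Z^2+y^2$ at every point where
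\[
-\epsilon_0\leq W\leq2,\qquad|rLW|\leq168,\qquad|\tilde p-1|\leq\delta.
\]
\end{lemma}
\begin{proof}
Take a smooth $k:\R\to[-1,1]$ with $k(W)=-1$ for $W\leq\frac14$ and $k(W)=1$ for $W\geq\frac74$. Set $\kappa_0=1+\eta k$. For $\tilde p=1$, the determinant of $\mc Q$ is
\[
W(2-W)+\eta\big((2W-1)k-k'\,rLW\big)-\eta^2k^2.
\]
This is at least $\frac\eta2-\eta^2$ for $W\in[0,\frac14]\cup[\frac74,2]$. For $W\in[\frac14,\frac74]$, it is at least $\frac7{16}-C\eta$. Fix $\eta>0$ so small that both bounds are positive. The claim follows by compactness.
\end{proof}

The second choice allows a much wider range of weights. It requires that $W$ be almost decreasing along outgoing rays near the axis.

\begin{lemma}\label{wide}
Let $2\gamma<p<2-2\gamma$ and $K>0$. Suppose that on $\Omega=\{t_0\leq t\leq t_1,\ v\leq V\}$,
\[
-\epsilon\leq W\leq2,\qquad|rLW|\leq K,\qquad rLW\leq Kr^{\delta/2},
\]
and that $y=0$ for $v\leq V-K$. Then, with a constant depending only on $p$, $\gamma$, and $K$,
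\[
\iint_\Omega\varrho^{p-1}\Big(y^2+\frac{Z^2}{(1+r)^2}\Big)dr\,dt+\sup_{u_0}\int_{\Omega\cap\{u=u_0\}}\varrho^pZ^2dr
\lesssim\int_{\Omega\cap\{t=t_0\}}(Z^2+y^2)dr+\iint_\Omega\varrho^{p-1}S^2dr\,dt.
\]
\end{lemma}
\begin{proof}
Take $\kappa=W+2\epsilon\geq\epsilon$ and $m=(\frac r{1+r})^p$, so that $\tilde p=\frac p{1+r}$. Then
\[
\mc Q\geq\tilde pZ^2-4\epsilon yZ+\big((2-\tilde p)\epsilon-Kr^{\delta/2}\big)y^2.
\]
The condition on $p$ is equivalent to $p(2-p)>4\epsilon$. Hence $\mc Q\gtrsim Z^2+y^2$ for small $r$. For all $r$, the bound $|rLW|\leq K$ gives $\mc Q\geq\frac12\tilde pZ^2-C(1+r)y^2$.

Now multiply \eqref{id} by $e^{-M(v-V)}$. Since $\Lb v=0$ and $Lv=2$, this creates the additional bulk term $2Mm\kappa y^2$. For large $M$, the total bulk controls $\varrho^{p-1}(y^2+(1+r)^{-2}Z^2)$. The exponential is comparable to one on the support of the solution. The source is handled by Cauchy's inequality, because $m^2/(r^2m')\simeq\varrho^{p-1}$.
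\end{proof}

\section{Nonlinear A Priori Estimates}\label{sec:apriori}
Fix an open ball $\mc U\subset\mc X$. All estimates below hold for $\mb f\in\mc U$ and $0\leq t<T(\mb f)$. In Lemmas \ref{typeI}--\ref{late}, we admit one further datum: $\psi_t=0$, and $\psi$ is a fixed smooth function which vanishes near $r=0$ and equals $\psi_\infty=2\psi_e$ for large $r$. Put
\[
A=rL\psi,\qquad P=L(r\psi)=\psi+A,\qquad e=r\psi_r-\Pi(\psi).
\]
Equation \eqref{wm} reads $\Lb P=-F(\psi)/r$. In all cases, the data satisfy
\begin{equation}\label{data}
|\partial_rP|+|F(\psi)|/r+|L\psi|+|\psi_t|+|L(r\psi_t)|\lesssim(1+r)^{-3}\qquad\text{at }t=0.
\end{equation}

\subsection{A scale-invariant bound}
The point of the next lemma is that its leading constant is universal.

\begin{lemma}\label{typeI}
With $\omega=r^{1/2}/(1+v)$, we have $|A|\leq20+C\omega$.
\end{lemma}
\begin{proof}
Write $\psi=\psi^0+\psi^1$, where $r\psi^0$ is the free one-dimensional wave with the data of $r\psi$ and with Dirichlet condition at $r=0$. Split $A$ and $P$ accordingly. We have $L(rA^0)=rLP^0$ and $|LP^0|\lesssim(1+v)^{-3}$. Integrating along the outgoing ray gives $r|A^0|\lesssim\min\{r^2(1+u_+)^{-3},1\}$. By distinguishing $r\leq v/4$ from $r\geq v/4$, we get $|A^0|\lesssim r(1+v)^{-2}\leq\omega$.

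Next, $P^1$ vanishes at $t=0$. Along an ingoing ray, it changes by at most $2\log(r''/r')$ between the radii $r'<r''$. In particular, $|P^1|\leq2\log(v/r)$. Furthermore, $r\psi^1$ is the integral of $P^1$ along the past outgoing ray. Therefore,
\[
|A^1|\leq4\log(v/r)+2.
\]
This is less than $20$ if $r\geq v/52$. It follows that $\Lambda:=\sup(|A|-20)_+/\omega$ is finite on each compact time interval.

Now let $r<v/52$, so that $u>50r$. Then
\[
A^1(u+r,r)=\frac1r\int_0^r\big[P^1(u+r,r)-P^1(u+r',r')\big]dr'.
\]
Move both points backwards along ingoing rays to the outgoing ray with retarded time $u-50r$. Their radii grow by $25r$. This changes the right-hand side by at most $4\log26+2<16$. To estimate $LP^1$ on the new ray, we use
\[
\Lb(LP^1)=\big(F(\psi)-F'(\psi)A\big)/r^2,\qquad LP^1|_{t=0}=-F(\psi)/r.
\]
Between the two new points, this yields
\[
|LP^1|\leq\frac C{(1+u)^3}+\int_{25r}^\infty\Big(42+\frac{2\Lambda\rho^{1/2}}{1+u}\Big)\frac{d\rho}{\rho^2}
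=\frac C{(1+u)^3}+\frac{42}{25r}+\frac{4\Lambda}{5r^{1/2}(1+u)}.
\]
The mean distance between the points is $r/2$, and $1+v\leq\frac{26}{25}(1+u)$. Hence $|A^1|\leq17+(C+\frac12\Lambda)\omega$. Altogether, $\Lambda\leq C+\frac12\Lambda$, with $C$ independent of the time interval.
\end{proof}

\subsection{Breaking the scaling}
\begin{lemma}\label{slow}
We have
\[
|r\psi_t|+|e|\lesssim r^{\delta/2}(1+u_+)^{-\delta}.
\]
\end{lemma}
\begin{proof}
The function $y=\psi_t$ solves \eqref{lin} with $W=F'(\psi)$ and $S=0$. We have $|rLW|\leq8|A|$. By Lemma \ref{typeI}, there is an $R$ such that $|A|\leq21$ outside $\{r\geq1/R,\ v\leq R\}$. So Lemma \ref{form} applies outside this set, and inside it $|\mc Q|\lesssim r(Z^2+y^2)$. Define
\[
\mc E_p(t)=\int_0^\infty r^p\big(Z^2+\kappa_0(W)y^2\big)dr.
\]
Use \eqref{id} with $m=r^p$ and $p=1\pm\delta$, apply Gronwall's inequality on $[0,R]$, and let $V\to\infty$. In view of \eqref{data}, we obtain
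\[
\sup_t\mc E_{1\pm\delta}(t)+\int_0^T\mc E_\delta(t)\,dt\lesssim1,
\]
and $\mc E_{1-\delta}$ is nonincreasing for $t\geq R$. For $t\geq2R$, there is a $t'\in[t/2,t]$ with $\mc E_\delta(t')\lesssim1/t$. H\"older's inequality gives $\mc E_{1-\delta}\leq\mc E_{1+\delta}^{1-2\delta}\mc E_\delta^{2\delta}$, so $\mc E_{1-\delta}(t)\lesssim(1+t)^{-2\delta}$. Using \eqref{id} once more, starting from $t_0=u_+$, we find on each outgoing ray that
\[
\int r^{1-\delta}Z^2dr\lesssim(1+u_+)^{-2\delta}.
\]
Since $Z=L(r\psi_t)$, Cauchy--Schwarz gives the bound for $r\psi_t$. If the ray starts at $t=0$, the initial value is $O(\varrho)$ and hence acceptable.

Put $\tilde e=e-r\psi_t$. Equation \eqref{wm} gives $rL(r\psi_r-r\psi_t)=F-A$. With \eqref{Pi} and $A=\Pi+\tilde e+2r\psi_t$, this becomes
\[
rL\tilde e=-(1+\Pi'(\psi))\,(\tilde e+2r\psi_t).
\]
As $1+\Pi'\geq0$, the quantity $|\tilde e|$ cannot increase along an outgoing ray while it exceeds $2|r\psi_t|$. It vanishes on the axis and is $O(\varrho)$ at $t=0$. The bound for $e$ follows.
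\end{proof}

\begin{lemma}\label{late}
For every small $\eta>0$, there is a $T_\eta$ such that $\|\psi(t,\cdot)-\psi_\infty\|_{L^\infty}<\eta$ whenever $T_\eta\leq t<T$.
\end{lemma}
\begin{proof}
By \eqref{en}, the inequality holds for $r\geq r_\eta$ with some large $r_\eta$. For $r\leq r_\eta$ and large $t$, Lemma \ref{slow} gives $|e|<\Pi(\eta)$. Recall that $r\psi_r=\Pi(\psi)+e$. So $|\psi-\psi_\infty|$ is strictly increasing in $r$ at any point where it equals $\eta$. It therefore cannot reach this value as $r$ decreases from $r_\eta$.
\end{proof}

\subsection{Higher derivatives}
Lemma \ref{slow} shows that $A=\Pi(\psi)+O(r^{\delta/2})$. Since $F''\Pi\leq0$, the potential $W=F'(\psi)$ satisfies
\begin{equation}\label{mono}
|rLW|\lesssim1,\qquad rLW=F''(\psi)A\leq Cr^{\delta/2}.
\end{equation}
Lemma \ref{wide} is thus available for every solution. Fix $T_1>0$ and let
\[
\Omega=\{0\leq t<\min\{T,T_1\},\ v\leq T_1+1\}.
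\]
From now on, constants may depend on $T_1$. We write $\partial^\alpha$ for a derivative of order $j=|\alpha|$ with respect to $t$ and to $\mb f$, the latter in the directions of unit vectors. Norms in $t$ are taken at fixed $r$ over the corresponding section of $\Omega$.

\begin{lemma}\label{high}
For every $\beta\in(\gamma,\frac1{100}]$, we have on $\Omega$
\[
\|\partial^\alpha\psi\|_{L^2_t}\lesssim r^{-(2j-1)\beta}\quad(1\leq j\leq6),\qquad
\|\partial^\alpha\psi\|_{L^\infty_t}\lesssim r^{-2j\beta}\quad(1\leq j\leq5).
\]
Moreover, $|\partial^\alpha e|\lesssim r^{19/10}$ for $0\leq j\leq3$ and $r\leq1$.
\end{lemma}
\begin{proof}
Let $y=\partial^\alpha\psi$ with $1\leq j\leq 6$. Then $y$ and $Z$ are bounded at $t=0$. The function $y$ solves \eqref{lin}, where $S$ is a sum of terms $F^{(n)}(\psi)\partial^{\alpha_1}\psi\cdots\partial^{\alpha_n}\psi$ with $n\geq2$, $|\alpha_i|\geq1$, and $\sum|\alpha_i|=j$. We claim that for $\max\{\nu',\gamma\}<\nu<1-\gamma$,
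\begin{equation}\label{transfer}
\|S\|_{L^2_t}\leq Nr^{-\nu'}\quad\Longrightarrow\quad\|y\|_{L^2_t}\lesssim(1+N)r^{-\nu}.
\end{equation}
Indeed, Lemma \ref{wide} with $p=2\nu$ bounds $\iint r^{2\nu-1}Z^2$ by $C(1+N)^2$. Integrating $Z$ along outgoing rays and applying Minkowski's inequality, we get
\[
r\|y(\cdot,r)\|_{L^2_t}\lesssim r+\int_0^r\|Z(\cdot,r')\|_{L^2_t}dr'\lesssim(1+N)r^{1-\nu}.
\]
Furthermore, $\|y\|_{L^\infty_t}^2\lesssim1+\|y\|_{L^2_t}\|y_t\|_{L^2_t}$. So the $L^2$ bounds for $y$ and $y_t$ imply the $L^\infty$ bound for $y$.

We argue by induction on $j$, for all $\beta$ at once, and we let $\beta'\in(\gamma,\beta)$. For $j=1$, we have $S=0$. For $y=\psi_{tt}$, we work on a compact time interval, where $N_2=\sup_rr^{3\beta}\|\psi_{tt}\|_{L^2_t}$ is finite. Then
\[
\|S\|_{L^2_t}\lesssim\|\psi_t\|_{L^\infty_t}\|\psi_t\|_{L^2_t}\lesssim(1+N_2^{1/2})\,r^{-\frac32(\beta+\beta')}.
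\]
By \eqref{transfer}, $N_2\lesssim1+N_2^{1/2}$, and so $N_2\lesssim1$.

We treat $\partial_tD\psi$ next, then $D^2\psi$, and then $j=3,\dots,6$. In each product, we place a factor of highest order in $L^2_t$ and the others in $L^\infty_t$. For $\partial_tD\psi$, it is $\psi_t$ that goes into $L^\infty_t$. The required $L^\infty$ bounds are already known at each step, since $\lfloor j/2\rfloor+1\leq j-1$ for $j\geq3$. This gives $\|S\|_{L^2_t}\lesssim r^{-(2j-1)\beta'}$, and \eqref{transfer} closes the induction.

Finally, \eqref{wm} and \eqref{Pi} imply
\begin{equation}\label{eode}
r\partial_re+(1+\Pi'(\psi))e=r^2\psi_{tt},\qquad e|_{r=0}=0.
\end{equation}
Differentiate this, integrate in $r$, and use $1+\Pi'\geq0$. By induction, $|\partial^\alpha e|\lesssim r^{2-2(j+2)\beta}$ for $j\leq3$. Now take $\beta=\frac1{100}$.
\end{proof}

\section{Reduction to a Scalar Function}\label{sec:a}
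Let $T_0$ be the time $T_\eta$ from Lemma \ref{late} for some $\eta<Q(1)$. Take any $T_1\geq T_0+2$ and set
\[
\mc D=\{(t,\mb f):\mb f\in\mc U,\ 0\leq t<\min\{T(\mb f),T_1\}\}.
\]
A dot will now denote $\partial_t$.

\begin{proposition}\label{a}
There is a positive function $a\in C^3(\mc D)$, bounded together with its derivatives up to order three, such that:
\begin{enumerate}[(i)]
\item If $a$ or $\lambda$ is sufficiently small, then $a=\lambda^\gamma(1+O(\lambda^{3/2}))$ and $|\psi\mp Q(r/\lambda)|\lesssim r^{3/2}$, where $\pm\psi_r(t,0)>0$.
\item We have $a\gtrsim1$ for $t\geq T_0$.
\item If $T(\mb f)<\infty$, then $T(\mb f)\leq T_0$ and $a(t,\mb f)\to0$ as $t\to T(\mb f)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $I=[Q(1),2\psi_e-Q(1)]$. Choose an even $C^5$ function $\tilde\Theta$ on $\R$ with $\tilde\Theta=\Theta$ on $I$ and $\tilde\Theta\geq1$ on $[0,Q(1)]$. For a small fixed $r_0$, define
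\[
a=r_0^\gamma\tilde\Theta(\psi(t,r_0))-\int_0^{r_0}\rho^{\gamma-1}\tilde\Theta'(\psi(t,\rho))e(t,\rho)\,d\rho.
\]
The derivative bounds follow from Lemma \ref{high}.

Fix $t$ and extend $Q$ as an odd function. Recall that $r\psi_r=\Pi(\psi)+e$ with $e=O(r^{3/2})$. As long as $|\psi|\leq Q(1)$, we have $\partial_r(Q^{-1}(\psi)/r)=(Q^{-1})'(\psi)e/r^2$. Thus,
\begin{equation}\label{core}
Q^{-1}(\psi)=r\psi_r(t,0)+O(r^{3/2}).
\end{equation}
Suppose first that $|\psi|<Q(1)$ on $[0,r_0]$. Then $\lambda\geq r_0/2$ and $a\geq r_0^\gamma/2$, if $r_0$ is small enough. This proves (ii).

Otherwise, $|\psi|$ reaches $Q(1)$ at a first radius $r_1\leq r_0$. By \eqref{core}, $r_1=\lambda(1+O(\lambda^{3/2}))$. For small $r_0$, we have $|e|<\Pi(Q(1))$, so $|\psi|$ stays in $I$ on $[r_1,r_0]$. There, \eqref{Pi} gives $\partial_r(r^\gamma\tilde\Theta(\psi))=r^{\gamma-1}\tilde\Theta'(\psi)e$. Hence,
\begin{equation}\label{aformula}
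a=r^\gamma\Theta(|\psi(t,r)|)-\int_0^r\rho^{\gamma-1}\tilde\Theta'(\psi)e\,d\rho\qquad\text{for all }r\in[r_1,r_0].
\end{equation}
Taking $r=r_1$ gives $a=\lambda^\gamma(1+O(\lambda^{3/2}))$, and in particular $a>0$. It follows that $\Theta(|\psi|)=(\lambda/r)^\gamma+O(r^{3/2})$ on $[r_1,r_0]$. Together with \eqref{core}, and with \eqref{en} for $r\geq r_0$, this proves (i).

For (iii), the bound $|\Pi(\psi)|\leq|\psi|$ yields $\partial_r(|\psi|/r)\leq|e|/r^2$. So $|\psi|/r\leq\lambda^{-1}+C$ for $r\leq1$. If $T<\infty$, we may temporarily take $T_1>T$, which does not change $T_0$. The continuation criterion gives $\liminf_{t\to T}\lambda=0$. By (i) and (ii), we get $T\leq T_0$. As $a$ is Lipschitz in $t$, it tends to zero.
\end{proof}

We record two consequences. First, suppose that $\mb f\in\mc U$ blows up at time $T$. Then:
\begin{equation}\label{limit}
\text{For $|\alpha|\leq2$, $\partial^\alpha a(t',\mb f')$ has a limit as $(t',\mb f')\to(T,\mb f)$ within $\mc D$.}
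\end{equation}
To see this, fix $t_1<T$ close to $T$, and a ball around $\mb f$ on which the lifespan exceeds $t_1$. Nearby points of $\mc D$ can be joined by short paths in $\mc D$, going down to $t=t_1$ and across this ball. Now use the bound on the third derivatives. We denote the limit by $\partial^\alpha a(T,\mb f)$.

Second, let $\mb f_n\to\mb f\in\mc U$ and $t<T_1$. By (iii) and continuous dependence:
\begin{equation}\label{closed}
\text{If $T(\mb f_n)>t$ and $a(\cdot,\mb f_n)\geq c>0$ on $[0,t]$ for all $n$, then $T(\mb f)>t$.}
\end{equation}

\section{Variation of the Initial Data}\label{sec:variation}
We show that a short incoming pulse moves $a$ and $\dot a$ at a prescribed time.

\begin{lemma}\label{pulse}
Let $(t_n,\mb f_n)\in\mc D$ satisfy $t_n\to t_*>0$ and $a(t_n,\mb f_n)\to0$. Suppose that $Da(t_n,\mb f_n)\to\ell_0$ and $D\dot a(t_n,\mb f_n)\to\ell_1$ in the norm of $\mc X^*$. Then, for each $\eta>0$:
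\begin{enumerate}[(i)]
\item $\ell_0$ vanishes on data supported in $\{r\geq t_*+\eta\}$;
\item $\ell_0$ and $\ell_1$ are linearly independent on data supported in $\{|r-t_*|<\eta\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Claim (i) follows from finite speed of propagation and \eqref{aformula} with a fixed $r<\eta/2$.

\textit{Step 1: Rescaling.} By passing to a subsequence and replacing $\psi$ by $-\psi$ if necessary, we may assume that $\psi_r(t_n,0)>0$. Fix $H\in C_c^\infty(-1,2)$ with $H',H''\geq0$ on $(-1,1]$ and $H'(0),H''(0)>0$. For small $h>0$, let $\mb q_h$ be the variation of the data for which $y=D\psi\,\mb q_h$ satisfies
\[
ry(0,r)=hH\big(\tfrac{r-t_n}h\big),\qquad ry_t(0,r)=H'\big(\tfrac{r-t_n}h\big).
\]
Here $n=n(h)$ is chosen so large that $|t_n-t_*|\leq h$, $a(t_n,\mb f_n)\leq h$, and $|\partial_t^iDa(t_n,\mb f_n)\mb q_h-\ell_i\mb q_h|\leq h$ for $i=0,1$. It suffices to prove that
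\begin{equation}\label{goal}
|\partial_t^iDa(t_n,\mb f_n)\mb q_h|\simeq h^{\gamma-i}\qquad\text{as }h\to0,\quad i=0,1.
\end{equation}

Replace $\psi$ and $y$ by $\psi(t_n+ht,hr)$ and $y(t_n+ht,hr)$. We work in the region $\{-t_n/h\leq t\leq0,\ v\leq1\}$. There, $y=0$ for $v\leq-1$. On the initial slice, $z=H(v)$ and $z_t=H'(v)$. The bounds \eqref{mono} persist uniformly in $h$, and Lemma \ref{high} gives
\[
|\partial_t^l\psi|\lesssim h^{1/2}\varrho^{-l/50}\quad(1\leq l\leq3),\qquad |e|+|e_t|\lesssim r^{19/10}\quad(r\leq1).
\]
At a fixed point of the new coordinates, the original function $a$ is $O(h)$, so the original $\lambda$ is $o(h)$. By Proposition \ref{a}, $|\psi|\to\psi_e$ and $W\to-\epsilon$ pointwise for $r>0$ as $h\to0$.

\textit{Step 2: Upper bounds.} Apply Lemma \ref{wide} successively to $\partial_t^iy$, with $p=(1+2i)/50$, for $i=0,\dots,3$. The initial terms are bounded uniformly in $h$. Each source is controlled by the preceding steps. The flux bound and Cauchy--Schwarz along outgoing rays give
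\begin{equation}\label{zb}
|\partial_t^iz|\lesssim\varrho^{2/5},\qquad 0\leq i\leq3.
\end{equation}
Differentiating \eqref{eode} in the direction $\mb q_h$, we then find that $\partial_t^iD(\tilde\Theta'(\psi)e)\mb q_h=O(r)$ for $i=0,1$ and $r\leq1$. Now differentiate \eqref{aformula}. For fixed $r\in(0,1)$ and small $h$, we obtain
\begin{equation}\label{Da}
h^{i-\gamma}\partial_t^iDa(t_n,\mb f_n)\mb q_h=r^\gamma\partial_t^i\big(\Theta'(\psi)y\big)(0,r)+O(r^{1+\gamma}),
\end{equation}
with a constant independent of $r$ and $h$. This proves the upper bounds in \eqref{goal}.

\textit{Step 3: Lower bounds.} In null coordinates, with $r'=(v'-u')/2$, define the positive operator
\[
\mc K\phi(u,v)=\frac14\int_u^v\int_{-\infty}^u\frac{\phi(u',v')}{r'^2}\,du'\,dv'.
\]
It satisfies $\mc Kr^{1/4}=\frac{16}3r^{1/4}$. Extend $z$ and $z_t$ by zero to the past of the initial slice. Integrating the equation along rays, we get at each fixed point, as $h\to0$,
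\begin{align*}
z&=H(v)-H(u)-\mc K(Wz),\\
z_t&=H'(v)-H'(u)-\mc K(Wz_t+W_tz)+o(1).
\end{align*}
By \eqref{zb}, the arguments of $\mc K$ are dominated by $Cr^{1/4}$. Take any sequence $h\to0$ and let $\phi$ be the pointwise lower limit of $\partial_t^iz$, where $i\in\{0,1\}$. Dominated convergence and Fatou's lemma yield
\[
\phi\geq H^{(i)}(v)-H^{(i)}(u)+\epsilon\mc K\phi\geq\epsilon\mc K\phi.
\]
So the negative part satisfies $\phi_-\leq\epsilon\mc K\phi_-$ and $\phi_-\lesssim r^{1/4}$. Since $\frac{16}3\epsilon<1$, it vanishes. Consequently,
\[
\liminf_{h\to0}\partial_t^iy(0,r)\geq\frac{H^{(i)}(r)-H^{(i)}(-r)}r\geq c>0
\]
for all small $r$. Moreover, $\Theta'(\psi(0,r))\to\Theta'(\psi_e)<0$ and $\psi_t(0,r)\to0$. For a sufficiently small fixed $r$, the right-hand side of \eqref{Da} therefore stays away from zero. This proves \eqref{goal}.
\end{proof}

\section{Proof of the Main Result}\label{sec:proof}
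All assertions are local in $\mc X$, so we may work in a large ball $\mc U$.

\subsection{Classification}
Dispersion of global solutions is Lemma \ref{late}. The description of blowup follows from Proposition \ref{a} and Taylor's formula, with $c_1=-\dot a(T,\mb f)$ and $c_2=\frac12\ddot a(T,\mb f)$. This proves (i).

\subsection{Generic behavior}
The set $\mc G\cap\mc U=\{\mb f\in\mc U:T(\mb f)>T_0\}$ is open, and $0\in\mc G$. Let $\mb f\in\mc B$. By \eqref{limit}, we have $\dot a\leq-c<0$ on a neighborhood of $(T(\mb f),\mb f)$ in $\mc D$, and $a\to0$ at this point. As $a$ is positive, all nearby data blow up near $T(\mb f)$ with $\dot a\leq-c$. So $\mc B$ is open.

Next, we show that blowup occurs. The additional datum of Section \ref{sec:apriori} has $\psi(t,0)=0$ and $\psi_\infty=2\psi_e$. By Lemma \ref{late}, its lifespan $T$ is finite. By \eqref{en}, the quantity $|\psi|/r$ is unbounded in $\{r\leq1\}$. Cutting the datum off outside $\{r\leq T+2\}$ gives an element of $\mc X\setminus\mc G$. In particular, $\partial\mc G\neq\emptyset$.

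It remains to show that every $\mb f\notin\mc G$ lies in the closure of $\mc B$. Write $T=T(\mb f)$. By Lemma \ref{pulse} and \eqref{limit}, there is a $\mb q$ such that $\partial_sa(t,\mb f+s\mb q)\leq-1$ for all admissible $(t,s)$ near $(T,0)$. For $t<T$ close to $T$, let
\[
s(t)=\inf\{s>0:T(\mb f+s\mb q)\leq t\}.
\]
Then $s(t)$ is nonincreasing, $0<s(t)\leq a(t,\mb f)$, and $T(\mb f+s(t)\mb q)\leq t$. Suppose that $\mb f+s(t)\mb q\notin\mc B$ for all $t$ in some interval $(t_1,T)$. Let $t<t'$ lie in this interval, with $s(t)\neq s(t')$. Then the solution with data $\mb f+s(t')\mb q$ blows up during $(t,t']$, and it does so with $\dot a=0$. Thus,
\[
0<s(t)-s(t')\leq a(t,\mb f+s(t')\mb q)\lesssim(t'-t)^2.
\]
It follows that $s(t)$ is constant, which contradicts $0<s(t)\to0$. This proves (ii).

\subsection{The threshold}
Since $\mc G$ and $\mc B$ are open and disjoint, all data in $\partial\mc G$ blow up with $c_1=0$.

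Call $\mb f_*\in\partial\mc G$ \emph{accessible} if it lies on the boundary of an open ball $\mc O\subset\mc G$. By a theorem of Edelstein \cite{E68}, the points of a Hilbert space that have a nearest point in a given nonempty closed set are dense. Applied to $\mc X\setminus\mc G$, this shows that accessible points are dense in $\partial\mc G$. Fix such a point $\mb f_*$, a small ball $\mc O$, and its inward unit normal $\mb n$ at $\mb f_*$. Write $T_*=T(\mb f_*)$.

\textit{Step 1: There is a single, nondegenerate contact.} As $\mc O$ is convex, $a$ extends to a nonnegative $C^{2,1}$ function on $[0,T_1]\times\overline{\mc O}$. Let $\mc Z$ be the zero set of the extension at $\mb f_*$. Then $T_*\in\mc Z\subset(0,T_0]$. For $t\in\mc Z$, the function $a(t,\cdot)$ attains its minimum over $\overline{\mc O}$ at $\mb f_*$. Hence,
\[
Da(t,\mb f_*)=c(t)(\mb n|\cdot)_{\mc X},\qquad c(t)\geq0.
\]
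Apply Lemma \ref{pulse} with $t_n=t$ and $\mb f_n=\mb f_*+\mb n/n$. It shows that $c(t)>0$. It also shows that the functionals $Da(t,\mb f_*)$ at two different times in $\mc Z$ cannot be proportional: the later one does not vanish on some data that the earlier one annihilates. So $\mc Z=\{T_*\}$.

By the same lemma, there is a $\mb q\perp\mb n$ with $D\dot a(T_*,\mb f_*)\mb q=-1$. For large fixed $K$ and small $s$, we have $\mb f_*+s\mb q+Ks^2\mb n\in\overline{\mc O}$. If $\ddot a(T_*,\mb f_*)$ were zero, Taylor's formula would give
\[
0\leq a(T_*+\tau,\mb f_*+s\mb q+Ks^2\mb n)\leq Cs^2-\tau s+O(|\tau|^3+|s|^3).
\]
For $\tau=2Cs$ and small $s$, this is false. Hence $\ddot a(T_*,\mb f_*)>0$.

\textit{Step 2: The global solutions lie above a graph.} Write $\mb f=\mb f_*+\mb q+s\mb n$ with $\mb q\perp\mb n$. Let
\[
J=[T_*-\eta,T_*+\eta],\qquad\mc V=\{\|\mb q\|<\eta_2,\ |s|<\eta_1\},\qquad \eta_2\ll\eta_1\ll\eta\ll1.
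\]
By \eqref{limit} and Step 1, every $\mb f\in\mc V$ has $T(\mb f)>T_*-\eta$ and satisfies
\begin{equation}\label{convex}
\ddot a\geq c,\qquad\partial_sa\geq c\qquad\text{on }J\cap[0,T(\mb f)).
\end{equation}
Moreover, $\dot a<0$ at $t=T_*-\eta$, and $\dot a>0$ at $t=T_*+\eta$ if the solution gets that far. By \eqref{convex} and \eqref{closed}, if $T(\mb f)>t$ for some $t\in J$, then this remains true when $s$ is increased within $\mc V$.

We claim that $\mb f\in\mc V$ is global as soon as $T(\mb f)>T_*+\eta$. The points of $\mc V$ with $s\geq\eta_1/2$ lie in $\mc O$. Since $\mc Z=\{T_*\}$, they satisfy $a\geq2c'$ on $[T_*+\eta,T_1)$, where $c'>0$ depends on $\eta$ but not on $\eta_1$. Join such a point to $\mb f$ by decreasing $s$. As long as the segment stays in $\mc G$, we have $a\geq2c'-C\eta_1\geq c'$ on $[T_*+\eta,T_1)$. For earlier times, $a$ is bounded below by \eqref{convex}. By \eqref{closed} and the openness of $\mc G$, the whole segment lies in $\mc G$.

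Thus $\mc G\cap\mc V=\{s>\sigma(\mb q)\}$ for some function $\sigma$. For $\mb q\neq0$, the point with $s=\|\mb q\|$ lies in $\mc O$ and has $a(T_*,\cdot)\lesssim\|\mb q\|$. Hence \eqref{convex} gives $|\sigma(\mb q)|\lesssim\|\mb q\|$, and $\sigma(0)=0$.

\textit{Step 3: The other side.} Let $\mb f\in\mc V$ with $s<\sigma(\mb q)$, so that $T(\mb f)\in J$. Suppose that $\dot a(T(\mb f),\mb f)=0$. For small $s'>0$, the datum $\mb f+s'\mb n$ has $a\geq cs'$ and $|\dot a|\leq Cs'$ at time $T(\mb f)$. By \eqref{convex}, it has $a\geq cs'-C^2s'^2/(2c)>0$ at all later times in $J$. So it is global by Step 2. This contradicts $s+s'<\sigma(\mb q)$. Hence $\mb f\in\mc B$. On the graph of $\sigma$, we have $c_1=0$, and $c_2>0$ by \eqref{convex}.

\textit{Step 4: Regularity of the graph.} For $\mb f\in\mc G\cap\mc V$, the minimum $a_*(\mb f)$ of $a(\cdot,\mb f)$ over $J$ is attained at a unique interior time $t(\mb f)$. At this time,
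\[
Da_*=Da,\qquad D^2a_*=D^2a-\frac{D\dot a\otimes D\dot a}{\ddot a}.
\]
Therefore $a_*$ is bounded in $C^2$, and $\partial_sa_*\geq c$. By \eqref{closed}, $a_*\to0$ as $s\downarrow\sigma(\mb q)$. For small $\theta>0$, the level sets $\{a_*=\theta\}$ are thus graphs of functions $\sigma_\theta$ which are uniformly bounded in $C^2$ and satisfy $|\sigma_\theta-\sigma|\leq\theta/c$. It follows that $\sigma\in C^{1,1}$.

Let $\Sigma$ be the union of the sets $\partial\mc G\cap\mc V$ over all accessible points. It has the properties stated in (iii).

\subsection{The scaling law}
Let $\mb f_0\in\Sigma\cap\mc V$, and let $\mb f\to\mb f_0$ within $\mc G$. By \eqref{limit} and \eqref{convex}, we have $t(\mb f)\to T(\mb f_0)$ and $\partial_sa_*(\mb f)\to\partial_sa(T(\mb f_0),\mb f_0)>0$. Along a transversal curve, $s-\sigma(\mb q)$ is asymptotic to a positive multiple of $\mu$. Integrating in $s$, we conclude that $a_*(\mb f_\mu)=(c_*+o(1))\mu$ for some $c_*>0$. Outside $J$, the function $a$ is bounded below. Proposition \ref{a} now gives
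\[
\max_{0\leq t\leq T(\mb f_0)+1}\lambda(t)^{-1}=(1+o(1))(c_*\mu)^{-1/\gamma}.
\]
This proves (iv) and completes the proof of Theorem \ref{main}.\qed

\end{document}
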